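\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\BDPP}{BDPP}

\title[Numerical Iitaka dimensions of line bundles]{The values of numerical Iitaka dimensions of line bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

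\begin{document}

\begin{abstract}
The numerical Iitaka dimensions of a pseudoeffective line bundle $L$ are the upper and lower growth exponents of $h^0(mL+A)$ for a sufficiently ample $A$. We determine all their possible values. Apart from zero, the upper exponents are exactly the real numbers at least one that are upper limits of computable sequences of rationals, and the lower exponents are exactly those that are lower limits of such sequences. In particular, a line bundle on a smooth projective variety over $\Q$ can have a noncomputable numerical Iitaka dimension. The proof records the run of an arbitrary counter machine in a pseudoeffective threshold. We also show that all these values from two onwards are taken by line bundles that are abundant in the sense of Boucksom--Demailly--P\u{a}un--Peternell. This answers questions of Nakayama and of Choi--Park in the negative.
\end{abstract}

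\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

All varieties in this paper are defined over $\C$. Let $X$ be a smooth projective variety of dimension $n$, and $D$ be a pseudoeffective $\R$-divisor on $X$. Fix a sufficiently positive ample $\Z$-divisor $A$. Nakayama \cite{N} obtained a numerical counterpart of the Iitaka dimension $\kappa(D)$ from the growth of $h^0(X,\lfloor mD\rfloor+A)$, and Lehmann \cite{Leh} obtained one from the decay of $\vol(D+\eps A)$. In the notation of Choi--Park \cite{CP}, the exponents in question are
$$
\kappa^{\R}_{\sigma,\sup}(D)=\limsup_{m\to\infty}\frac{\log h^0(X,\lfloor mD\rfloor+A)}{\log m}
$$
and
$$
\kappa^{\R}_{\vol,\sup}(D)=\limsup_{\eps\to0+}\left(n-\frac{\log\vol(D+\eps A)}{\log\eps}\right),
$$
together with $\kappa^{\R}_{\sigma,\inf}(D)$ and $\kappa^{\R}_{\vol,\inf}(D)$, which are defined by lower limits.

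If $D$ is nef, all four numbers equal the integer $\nu_{\BDPP}(D)$ of Boucksom--Demailly--P\u{a}un--Peternell \cite{BDPP}. Lesieutre \cite{Les} found a divisor for which they equal $3/2$, and Choi--Park \cite{CP} deduced that they can exceed $\nu_{\BDPP}(D)$ by any amount. Filip--Lesieutre--Tosatti \cite{FLT} related these exponents on Wehler varieties to cusp excursions of hyperbolic geodesics, and showed that the upper and lower exponents can differ. The divisors in these examples have irrational coefficients, and it is those coefficients that produce the unusual growth. This leaves open what kind of number the numerical Iitaka dimension of a \emph{line bundle} is.

\medskip

Our main result is a complete answer. Let $\mc E_{\sup}$ (resp. $\mc E_{\inf}$) be the set of real numbers of the form $\limsup q_i$ (resp. $\liminf q_i$), where $(q_i)$ is a sequence of rational numbers produced by an algorithm.

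\begin{theorem}\label{thm:main}
Let $\diamond=\sup$ or $\inf$. For a real number $\alpha$, the following are equivalent:
\begin{enumerate}
\item[$(1)$] There is a pseudoeffective Cartier divisor $L$ on a smooth projective variety $X$ such that $\kappa^{\R}_{\sigma,\diamond}(L)=\alpha$.
\item[$(2)$] Either $\alpha=0$, or $\alpha\geq1$ and $\alpha\in\mc E_\diamond$.
\end{enumerate}
In $(1)$, one can take $X$ and $L$ to be defined over $\Q$. The same statements hold for $\kappa^{\R}_{\vol,\diamond}$.
\end{theorem}

Thus every real algebraic number $\alpha\geq1$ is a numerical Iitaka dimension of a line bundle, and so is $\pi$. So is the noncomputable number $1+\sum 4^{-i}$, where $i$ runs over the indices of the halting Turing machines. Moreover, $\mc E_{\sup}\neq\mc E_{\inf}$ by \cite{ZW}, so the upper and lower dimensions do not even have the same set of values. The same classes of real numbers describe the growth exponents of multidimensional subshifts of finite type \cite{Me}, and $\mc E_{\sup}$ describes the irrationality exponents of computable numbers \cite{BBS}.

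\medskip

The implication $(1)\Rightarrow(2)$ is easy. For the converse, we must make complete linear series carry out an arbitrary computation. This is done by the following theorem, in the quantitative form of Theorem \ref{thm:machine2}. Counter machines are recalled in Section \ref{sec:prelim}.

\begin{theorem}\label{thm:machine}
For every counter machine, there are a real number field $F$ and an element $\Lambda>1$ of $F$ with the following property. Start the machine in any configuration, and let $\mc T\subseteq\Z_{\geq0}$ be the set of times at which its state lies in a given set. Then there are a smooth projective rational variety $Z$, a divisor $B$ on $Z$ with coefficients in $F$, and a Cartier divisor $C$ on $Z$ such that
$$
B+xC\text{ is pseudoeffective}\quad\Longleftrightarrow\quad x=\sum_{m\in\mc T}\Lambda^{-m}.
$$
\end{theorem}

To prove it, we simulate the machine by the orbit of a divisorial valuation under a periodic sequence of birational maps. The maps are elementary transformations of the kind used in \cite{GHK} and \cite{TT}. Following an idea of Blanc \cite{Bl}, we arrange that each of them is the identity near the centers of the others. A scaling argument modelled on \cite{Les} then expresses a pseudoeffective threshold as a series along the orbit, in the manner of a canonical local height \cite{CS}.

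We apply Theorem \ref{thm:machine} to lacunary series. Their Diophantine properties, which we control as in \cite{BBS}, determine the volume growth of an $\R$-divisor on a blow-up of an abelian variety. This step is an analogue of the cusp excursions of \cite{FLT}. Finally, we remove the irrational coefficients by means of projective bundles, a device going back to Cutkosky \cite{C}.

\medskip

Choi--Park call $D$ \emph{abundant} if $\kappa(D)=\nu_{\BDPP}(D)$. They ask whether this forces $\kappa(D)=\kappa_\nu(D)$, where $\kappa_\nu(D)$ is Nakayama's numerical dimension defined by numerical dominance, an upper bound for all four exponents above. They also ask whether the numerical Iitaka dimensions of $D$ agree with those of the positive part $P_\sigma(D)$ of its divisorial Zariski decomposition, and whether $t\ord_\Gamma(\|D\|)-\ord_\Gamma(\|tD+A\|)$ is bounded in $t$ for every prime divisor $\Gamma$ \cite[Questions 3.8 and 3.9]{CP}. The last two problems are due to Nakayama \cite[p.~165 and Problem V.1.8]{N}. We show that abundance imposes no restriction on the values from two onwards.

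\begin{theorem}\label{thm:abundant}
Let $\diamond=\sup$ or $\inf$, and let $\alpha\in\mc E_\diamond$ with $\alpha\geq2$. Then there is an effective Cartier divisor $L$ on a smooth projective variety such that $P_\sigma(L)$ is a base point free Cartier divisor and
$$
\kappa(L)=\nu_{\BDPP}(L)=1,\qquad \kappa^{\R}_{\sigma,\diamond}(L)=\alpha .
$$
\end{theorem}

\begin{corollary}\label{cor:nakayama}
The three questions above have negative answers, already for a Cartier divisor on a smooth projective fourfold.
\end{corollary}

Section \ref{sec:prelim} collects facts on volumes and counter machines. In Section \ref{sec:properties}, we prove the easy half of Theorem \ref{thm:main} and explain how to remove irrational coefficients. Theorem \ref{thm:machine} is proved in Section \ref{sec:machine}, and the proof of Theorem \ref{thm:main} is completed in Section \ref{sec:values}. Section \ref{sec:abundant} contains the proofs of Theorem \ref{thm:abundant} and Corollary \ref{cor:nakayama}.

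%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}\label{sec:prelim}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We write $f\lesssim g$ if $f$ is at most a constant multiple of $g$, and $f\asymp g$ if $f\lesssim g\lesssim f$. The number $\eps>0$ is always sufficiently small. If $R\subseteq\R$ is a $\Q$-vector subspace containing $\Q$, an \emph{$R$-divisor} is a divisor with coefficients in $R$.

\subsection{Volume growth}
For a pseudoeffective $\R$-divisor $D$ and a big $\R$-divisor $A$ on a smooth projective variety of dimension $n$, put
$$
V_D(\eps):=\vol(D+\eps A).
$$
Adding a pseudoeffective class does not decrease the volume, so $V_D(c\eps)\leq c^nV_D(\eps)$ for $c\geq1$. Hence, up to $\asymp$, the function $V_D$ does not depend on $A$ and is unchanged when $\eps$ or $D$ is multiplied by a positive constant. We abbreviate
$$
\kappa_\diamond(D):=\kappa^{\R}_{\vol,\diamond}(D)\qquad(\diamond=\sup,\inf).
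$$
On a product, $D\boxplus D'$ denotes the sum of the pullbacks of $D$ and $D'$. Its volume is $\vol(D)\vol(D')$ times a binomial coefficient. In particular,
\begin{equation}\label{eq:power}
\kappa_\diamond(D^{\boxplus l})=l\,\kappa_\diamond(D).
\end{equation}

\subsection{Projective bundles}
For divisors $C=(C_1,\dots,C_k)$ and $x\in\R^k$, we write $x\cdot C=\sum x_iC_i$. The next construction is standard (see \cite{C}, \cite{KLM}).

\begin{lemma}\label{lem:bundle}
Let $Y$ be a smooth projective variety, $B$ be an $R$-divisor, $C_1,\dots,C_k$ be $\Q$-divisors, and $A$ be a big $\R$-divisor on $Y$. Let $\Delta\subseteq\R^k$ be a $k$-dimensional rational simplex such that $B+x\cdot C$ is pseudoeffective for some $x\in\Delta$. Then there is a pseudoeffective $R$-divisor $L$ on a $\PP^k$-bundle over $Y$ such that
$$
V_L(\eps)\asymp\int_\Delta\vol(B+x\cdot C+\eps A)\,dx .
$$
\end{lemma}

\begin{proof}
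Let $v_0,\dots,v_k$ be the vertices of $\Delta$, and choose an integer $q>0$ such that all $G_i=qv_i\cdot C$ are integral. Let $\pi\colon\PP(\bigoplus\mc O_Y(G_i))\to Y$ have tautological divisor $\xi$, and put $L=\xi/q+\pi^*B$. We have $\pi_*\mc O(m\xi)=\bigoplus_{\sum m_i=m}\mc O_Y(\sum m_iG_i)$. Counting sections and passing to Riemann sums gives
$$
\vol(\xi/q+\pi^*B')=c\int_\Delta\vol(B'+x\cdot C)\,dx
$$
for all $\Q$-divisors $B'$, with $c>0$ independent of $B'$. By continuity, this holds for $\R$-divisors. Taking $B'=B+\eps A$ shows that $L$ is pseudoeffective, and taking $B'=B+A$ shows that $L+\pi^*A$ is big. Since $L+\eps\pi^*A=(1-\eps)L+\eps(L+\pi^*A)$, the lemma follows.
\end{proof}

\subsection{Powers of an elliptic curve}
Fix an elliptic curve $E$ over $\Q$ without complex multiplication. We identify $N^1(E^g)_\Q$ with the space of rational symmetric $g\times g$ matrices, so that the kernel of the map $E^g\to E$ given by $v\in\Z^g\setminus\{0\}$ has class $vv^{T}$. A real class $Q$ is pseudoeffective if and only if it is positive semidefinite, and then $\vol(Q)=g!\det Q$. For positive definite $Q$, put
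$$
\tau(Q):=\Big(\min_{v\in\Z^g\setminus\{0\}}v^TQ^{-1}v\Big)^{-1}.
$$
This function is monotone and homogeneous of degree one.

\begin{lemma}\label{lem:blowup}
Let $g\geq2$, and let $\pi\colon Y_g\to E^g$ be the blow-up of the origin, with exceptional divisor $G$. Then $\vol(\pi^*Q-\delta G)\leq\vol(Q)$ for all $Q$ and all $\delta\in\R$. There is a constant $c_g$ such that, for every positive definite $Q$,
\begin{enumerate}
\item[$(1)$] $\vol(\pi^*Q-\delta G)\geq2^{-g}\vol(Q)$ if $0\leq\delta\leq\tau(Q)/2$;
\item[$(2)$] $\vol(\pi^*Q-\delta G)=0$ if $\delta\geq c_g\tau(Q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first inequality follows by pushing forward. Let $v$ attain the minimum defining $\tau(Q)$. By the Cauchy--Schwarz inequality, $\tau(Q)vv^T\leq Q$. Since $\pi^*(vv^T)-G$ is effective, we get $\vol(\pi^*Q-\delta G)\geq\vol(Q-\delta vv^T)\geq\vol(Q/2)$ in case $(1)$.

For $(2)$, note that $\mathrm{GL}_g(\Z)$ acts on $Y_g$ and preserves $G$. So we may assume that $Q^{-1}$ is Minkowski reduced. Then $Q^{-1}$ is comparable to its diagonal part, with constants depending only on $g$. Hence $Q\leq c\,\tau(Q)I$ with $c=c(g)$. It remains to observe that $\pi^*I-\delta G$ is not big for large $\delta$.
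\end{proof}

Let $F\subseteq\R$ be a number field of degree $g$ with integral basis $\omega_1,\dots,\omega_g$, and let $\iota$ be its given embedding. For $x\in F\otimes\R$, denote by $x_\sigma$ its image under an embedding $\sigma\colon F\to\C$. Using the basis, we regard the quadratic forms
$$
Q_x(y):=\Tr(xy^2),\qquad H_F(y):=\sum_\sigma|y_\sigma|^2
$$
on $F\otimes\R$ as classes on $E^g$. The map $x\mapsto Q_x$ is linear and defined over $\Q$. The form $Q_x+\eps H_F$ is positive definite if and only if
\begin{equation}\label{eq:trace}
x_\sigma>-\eps\ \text{ for real }\sigma,\qquad|x_\sigma|<\eps\ \text{ for nonreal }\sigma .
\end{equation}
Its determinant is a constant times $\prod(x_\sigma+\eps)\prod(\eps^2-|x_\sigma|^2)$, with one factor for each real or complex place. Let $\mathbf e\in F\otimes\R$ be the element with $\mathbf e_\iota=1$ and $\mathbf e_\sigma=0$ for $\sigma\neq\iota$.

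\subsection{Counter machines}
A \emph{counter machine} has finitely many states and finitely many counters with values in $\Z_{\geq0}$. A \emph{configuration} consists of a state and the values of the counters. In one step, the machine moves to a new state and adds an integer $\geq-1$ to each counter. These actions depend only on the current state and on which counters are zero, and a counter that is zero is never decreased. By Minsky's theorem \cite[Chapter 14]{Mi}, there is a universal counter machine, which runs any algorithm whose code is supplied in a counter.

\begin{lemma}\label{lem:timer}
There is a counter machine with disjoint sets of states $T_0,T_1$ having the following property. For every bounded computable sequence of rationals $q_i\geq4$, there is an initial configuration such that the times at which the state lies in $T_0\cup T_1$ form an infinite sequence $m_0<m_1<\cdots$, the state at time $m_j$ lies in $T_{j\bmod2}$, and
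$$
\liminf_{j\to\infty}\frac{m_{j+1}}{m_j}=\liminf_{i\to\infty}q_i,\qquad
\limsup_{j\to\infty}\frac{m_{j+2}}{m_j}=\Big(\limsup_{i\to\infty}q_i\Big)^2 .
$$
\end{lemma}

\begin{proof}
Write $q_i=3+2a_i/b_i$ with computable, strictly increasing sequences of positive integers $a_i,b_i$. The machine has two parts that run in parallel.

The first part is a universal machine. For $i=1,2,\dots$, it puts $(a_i,b_i)$ into two output counters, taking at least $i(a_i+b_i)$ steps to do so. It then declares the pair ready and waits until the pair has been removed.

The second part works in rounds, beginning when the first pair is ready. We let $m_j$ be the starting time of round $j$, marked by a state in $T_{j\bmod 2}$. This part stores a pair $(a,b)$. At the start of an even round, it replaces the stored pair by a new one if one is ready, which takes $O(a+b)$ steps.

The second part also has two counters $y,y'$ whose sum is the current time. Every step adds one to $y'$, and whenever $y$ is decreased, one more is added to $y'$. A round starts with $y'=0$ and repeats the following loop until $y=0$:
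\begin{enumerate}
\item[(i)] move $a$ to a spare counter and back, one unit per step;
\item[(ii)] do the same with $b$, and during the first $b$ of these steps decrease $y$ by one per step as long as it is positive.
\end{enumerate}
Then $y$ and $y'$ exchange roles, and the next round starts.

Round $j$ takes $(2a+2b+O(1))\lceil m_j/b\rceil+O(a+b)$ steps. If it uses the $i$-th pair, then $m_j\geq i(a_i+b_i)$, so $m_{j+1}/m_j=q_i+O(1/i)$. Every pair is used in finitely many consecutive rounds, and in at least two. The two equalities follow.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Properties of numerical Iitaka dimensions}\label{sec:properties}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We first record that sections and volumes may be used interchangeably. Only standard tools are needed.

\begin{lemma}\label{lem:compare}
Let $L$ be a pseudoeffective Cartier divisor on a smooth projective variety $X$ of dimension $n$, and $A$ be a sufficiently positive $\Z$-divisor. Then $h^0(X,mL+A)\asymp m^nV_L(1/m)$ for large $m$. In particular, $\kappa^{\R}_{\sigma,\diamond}(L)=\kappa_\diamond(L)$.
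\end{lemma}

\begin{proof}
By \cite[Lemma 3.3]{CP}, we have $h^0(mL+A)\leq\vol(mL+2A)$. For the other direction, take very ample divisors $H,G$ such that $G-K_X-(n+1)H$ is very ample. For an integer $l\geq0$, let $D=lL+H$, and let $\mc J=\mc J(\|D\|)$ be its asymptotic multiplier ideal. By \cite[Sections 11.1 and 11.2]{Laz}, the sheaf $\mc O_X(D+G)\otimes\mc J$ is globally generated, and the base ideal of $|kD|$ is contained in $\mc J^k$ for all $k$. In particular, $lL+H+G$ has a nonzero section for every $l\geq0$.

Let $\mu\colon Y\to X$ be a log resolution with $\mc J\mc O_Y=\mc O_Y(-N)$. Then $M=\mu^*(D+G)-N$ is base point free, and $0<\vol(D)\leq M^n$. By Kawamata--Viehweg vanishing, $j\mapsto h^0(K_Y+jM)$ is a polynomial for $j\geq1$. Its $n$-th finite difference is $M^n$, so
$$
\vol(D)\leq2^n\max_{1\leq j\leq n+1}h^0(K_Y+jM)\leq2^n\max_{1\leq j\leq n+1}h^0(K_X+j(D+G)).
$$
Now take $l=\lfloor m/(n+1)\rfloor$ and multiply by a nonzero section of $(m-jl)L+H+G$. If $A-K_X-(n+2)(H+G)$ is effective, we obtain $\vol(lL+H)\leq2^nh^0(mL+A)$.
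\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, $(1)\Rightarrow(2)$]
The data $X,L,A$ are defined over a finitely generated field. Such a field has a presentation in which the field operations and equality are computable. Hence $m\mapsto h^0(X,mL+A)$ can be computed by Gr\"obner bases. Approximating $\log h^0(X,mL+A)/\log m$ within $1/m$ by a rational number, we see that $\alpha\in\mc E_\diamond$. By \cite[Propositions 3.1 and 3.10]{CP}, we have $\alpha=0$ if $\nu_{\BDPP}(L)=0$, and $\alpha\geq\nu_{\BDPP}(L)\geq1$ otherwise.
\end{proof}

We now describe the real numbers that can be removed from the coefficients of a divisor while keeping track of its numerical Iitaka dimensions.

\begin{definition}\label{def:isolated}
A point $s\in\R^k$ is \emph{isolated over $R$} if there are a smooth projective variety $Z$, an $R$-divisor $B$, $\Q$-divisors $C_1,\dots,C_k$, a big $\R$-divisor $A$ on $Z$, a neighborhood $\Omega$ of $s$, and $e\in\Q$ such that
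\begin{enumerate}
\item[(a)] $\vol(B+x\cdot C+\eps A)=0$ for all $x\in\Omega$ with $|x-s|>\eps^{1/3}$;
\item[(b)] $\int_\Omega\vol(B+x\cdot C+\eps A)\,dx=\eps^{e+o(1)}$ as $\eps\to0$.
\end{enumerate}
We call $(k,\dim Z,e)$ the \emph{type}.
\end{definition}

If $s$ is isolated over $R$ and $\rho>0$ is real, then $\rho s$ is isolated over $\Q+\rho R$ with the same type. Indeed, it suffices to replace $B,A,\Omega$ by $\rho B,\rho^{-2}A,\rho\Omega$.

\begin{proposition}\label{prop:eliminate}
Let $s\in\R^k$ be isolated over $R$. Let $D=D_0+s\cdot D'$ be a pseudoeffective divisor on a smooth projective variety $Y$, where $D_0$ is an $R$-divisor and $D'$ is a $k$-tuple of $\Q$-divisors. Then there is a pseudoeffective $R$-divisor $L$ on a smooth projective variety $X$ such that
$$
\kappa_\diamond(L)=\tfrac14\kappa_\diamond(D)+c\qquad(\diamond=\sup,\inf),
$$
where $c\in\Q$ and $\dim X$ depend only on $\dim Y$ and the type.
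\end{proposition}

\begin{proof}
Take the data of Definition \ref{def:isolated} and an ample $\Z$-divisor $A_Y$ on $Y$. On $Y\times Z\times E^2\times E^2$, consider the classes
$$
(D_0+x\cdot D'+zA_Y)\boxplus(B+x\cdot C)\boxplus
\begin{pmatrix}1&y\\y&0\end{pmatrix}\boxplus\begin{pmatrix}1&z\\z&y\end{pmatrix},
$$
and the big class $A_Y\boxplus A\boxplus I\boxplus I$. By (a) and (b), $B+s\cdot C$ is pseudoeffective, so the class at $(x,y,z)=(s,0,0)$ is pseudoeffective. Apply Lemma \ref{lem:bundle} to a rational simplex in $\Omega\times\R^2$ containing this point in its interior. The integrand is a constant times a product of four volumes.

Where the integrand is nonzero, we have $|x-s|\leq\eps^{1/3}$, $|y|\lesssim\eps^{1/2}$, and $|z|\lesssim\eps^{1/4}$. There the first, third and fourth volumes are at most constant multiples of $V_D(\eps^{1/4})$, $\eps$, and $\eps^{1/2}$. The reverse estimates hold on the region
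$$
|x-s|\leq\eps^{1/3},\qquad\tfrac13\eps^{1/2}\leq y\leq\tfrac12\eps^{1/2},\qquad\tfrac13\eps^{1/4}\leq z\leq\tfrac12\eps^{1/4},
$$
because $|x-s|=o(z)$ there. By (b), it follows that
$$
V_L(\eps)=\eps^{e+9/4+o(1)}\,V_D(\eps^{1/4}).
$$
This proves the assertion with $c=\dim X-e-\frac94-\frac14\dim Y$.
\end{proof}

\begin{lemma}\label{lem:algebraic}
An integral basis $(\omega_1,\dots,\omega_g)$ of a number field $F\subseteq\R$ is isolated over $\Q$.
\end{lemma}

\begin{proof}
In the rational coordinates $\Tr(\omega_ix)$ on $F\otimes\R$, the given point is $\mathbf e$. Choose $u\in F$ that is positive at $\iota$ and negative at all other real places. On $E^g\times E^g\times E\times E$, consider the classes
$$
Q_x\boxplus Q_{ux}\boxplus(\Tr x-1)\boxplus(1-\Tr x),
$$
and take $A=H_F\boxplus H_F\boxplus1\boxplus1$. By \eqref{eq:trace}, the volume after adding $\eps A$ vanishes unless $|x-\mathbf e|\lesssim\eps$. By the determinant formula, this volume is $\lesssim\eps^{2g}$ everywhere, and it is $\asymp\eps^{2g}$ when $|x-\mathbf e|\leq c\eps$ for a small $c>0$. So Definition \ref{def:isolated} holds with $e=3g$.
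\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Pseudoeffective thresholds from counter machines}\label{sec:machine}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

This section is devoted to the following statement. It implies Theorem \ref{thm:machine}, since the set of $x$ for which $B+xC$ is pseudoeffective is convex.

\begin{theorem}\label{thm:machine2}
For every counter machine, there are positive integers $p,n$ and a real algebraic unit $\lambda>1$ with the following properties.
\begin{enumerate}
\item[$(1)$] The number $\lambda^{-1}$ is a conjugate of $\lambda$, and all conjugates other than $\lambda^{\pm1}$ have absolute value one.
\item[$(2)$] Take any initial configuration and any set $T$ of states, and let $\mc T$ be the set of times at which the state lies in $T$. Then $S=\sum_{m\in\mc T}\lambda^{-2pm}$ is isolated over $\Q(\lambda)$, on a rational variety, with type $(1,2n,n+\frac12)$.
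\end{enumerate}
\end{theorem}

Fix the machine, the initial configuration, the set $T$, and a sign $\eta=\pm1$. We construct one variety for each sign. The two signs will give the two inequalities $x\geq S$ and $x\leq S$.

\subsection{A periodic list of instructions}
We use registers numbered $1,\dots,r$, each of which is a bit or a counter. The \emph{reading} of a bit is its value. The reading of a counter is $1$ if its value is zero, and $0$ otherwise. An \emph{instruction} is a tuple $(i,c,\mu,\nu)$, where $i$ is a register, $c\in\{0,1\}$, and $\mu,\nu$ are $\{0,1,2\}$-valued functions of the readings of the registers other than $i$. Only the following cases will occur when an instruction is executed:
\begin{enumerate}
\item[(i)] $\nu=\mu$, and nothing happens;
\item[(ii)] register $i$ is a bit, $\nu-\mu=2$, and the bit is set to $c$;
\item[(iii)] register $i$ is a counter, $c=0$, $\nu-\mu=\pm2$, and $\pm1$ is added to the counter, which stays nonnegative.
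\end{enumerate}
The instruction $I^{-1}$ is obtained from $I$ by exchanging $\mu$ and $\nu$.

Store the state of the machine in bits. One step of the machine can be performed by a fixed list $I_0,\dots,I_{P-3}$ of instructions with $\mu+\nu=2$. First copy all readings into spare bits, using two instructions for each bit. Then update the counters and the state according to the spare bits.

We append two instructions. The instruction $I_{P-2}$ is attached to a register other than the spare bits. It has $\mu=\nu=1-\eta$ if the state saved in the spare bits lies in $T$, and $\mu=\nu=1$ otherwise. The instruction $I_{P-1}$ adds one to a new counter, the \emph{flag}, which is initially zero. Finally, we redefine $\mu=\nu=1$ in $I_0,\dots,I_{P-2}$ whenever the flag is nonzero. Then the cycle
$$
I_0,\dots,I_{P-1},\ I_0^{-1},\dots,I_{P-1}^{-1}
$$
performs one step of the machine, because its second half only resets the flag.

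We repeat this cycle forever, and we divide each execution of an instruction into three \emph{moves}. Number the moves by $j=0,1,2,\dots$, and put $p=3P$. Let $\mu_j,\nu_j$ be the values of $\mu,\nu$ in the execution that contains move $j$. Then
\begin{equation}\label{eq:cost}
\frac{\mu_j+\nu_j}2=\begin{cases}1-\eta&\text{if }j-2pm\in\{p-6,p-5,p-4\}\text{ for some }m\in\mc T,\\1&\text{otherwise.}\end{cases}
\end{equation}

\subsection{Birational maps}
Put $d=3r$, $k=d+3$, and $K=2k+3$. Take variables $a_0,\dots,a_{p-1}$, indexed modulo $p$ and grouped into consecutive triples. A \emph{ratio} is a quotient of two distinct variables of the same triple. Let $\mc R$ be the algebra generated over $\C[t^{\pm1},x_0,x_1,\dots,x_r]$ by the ratios. Then
$$
U=\operatorname{Spec}\mc R\cong\mathbb A^{r+1}\times\mathbb G_m^{2P+1},
$$
and we set $n=\dim U$. As coordinates on $U$, we use $t$ and the tuple $z$ formed by the $x_i$ and the ratios $a_{3l+1}/a_{3l}$, $a_{3l+2}/a_{3l}$.

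For $0\leq j<p$, let $(i,c,\mu,\nu)=I_{\lfloor j/3\rfloor}$. The \emph{$j$-th grading} of $\mc R$ gives weight one to $a_j$, gives weight one to $x_i-c$ if $3\mid j$, and gives weight zero to all remaining variables. Let $Q_j$ be the sum of the $k$-th powers of all ratios that do not involve $a_j$. With $\chi_1(x)=x^3$ and $\chi_0(x)=(1-x)^3$, put
$$
P_\mu=\sum_{\rho}t^{\mu(\rho)}\prod_{l\neq0,i}\chi_{\rho_l}(x_l),
$$
where $\rho$ runs over all possible readings of the registers other than $i$. Define
$$
M_j=t^{-K}P_\mu+Q_j+x_0,\qquad N_j=t^{-K}P_\nu+Q_j-x_0 .
$$
These have weight zero in the $j$-th grading. They are linear in $x_0$ with leading coefficient $\pm1$, so they are prime, and they are not associated. We extend the gradings to all $j\geq0$ with period $p$, and we put $(M_{j+p},N_{j+p})=(N_j,M_j)$.

Let $\phi_j$ be the automorphism of $\mc R[1/M_jN_j]$ that multiplies the elements of weight $e$ in the $j$-th grading by $(N_j/M_j)^e$. It extends to the function field of $U$ and fixes $t$.

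A $\Z$-valued valuation $w$ \emph{represents} the contents of the registers if $w(t)=1$, $w(x_0)\geq0$, and
$$
\begin{array}{ll}
w(x_i-h)>0&\text{when register $i$ is a bit of value }h,\\[2pt]
w(t^{-2h}x_i-1)>0&\text{when register $i$ is a counter of value }h .
\end{array}
$$
The initial contents are represented by a divisorial valuation $w_0$ that is zero on all ratios. To construct it, write $x_i=h+t^lX_i$ or $x_i=t^{2h}+t^lX_i$ with $l$ large, and take the Gauss extension of $\ord_t$ with respect to the $X_i$ and the remaining coordinates. Define divisorial valuations by $w_{j+1}=w_j\circ\phi_j$, and put
$$
\gamma_j=K-\frac{\mu_j+\nu_j}2\in[1,K].
$$

\begin{lemma}\label{lem:simulate}
For every $j$, we have $w_j(x_l)\geq0$ for all $l$, $|w_j(u)|\leq2$ for all ratios $u$, and $w_j(M_jN_j)=-2\gamma_j$.
\end{lemma}

\begin{proof}
We show by induction that, whenever $3\mid j$, the valuation $w_j$ represents the current contents and is zero on all ratios.

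Assume this for some $j$, and let $(i,c,\mu,\nu)$ be the instruction to be executed. Modulo elements of positive value, each $x_l$ with $l\geq1$ equals the reading of its register. In $P_\mu$, the term of the actual reading is therefore $t^{\mu_j}(1+f)$ with $w_j(f)>0$, and all other terms have value at least $3$. Also $w_j(t^K(Q_j\pm x_0))\geq K-2k=3$. So, up to factors of the form $1+f$ with $w_j(f)>0$, we have
$$
M_j=t^{\mu_j-K},\qquad N_j=t^{\nu_j-K}.
$$
This computation used only the registers other than $i$, the bound $w_j(x_0)\geq0$, and the bound $|w_j(u)|\leq2$ on ratios.

Up to such a factor, $\phi_j$ multiplies both $x_i-c$ and $a_j$ by $t^{\nu_j-\mu_j}$. By (i)--(iii), $w_{j+1}$ represents the new contents, and the ratios still have values in $[-2,2]$. The same computation thus applies to the moves $j+1$ and $j+2$. They fix all $x_l$, and they multiply $a_{j+1}$ and $a_{j+2}$ by the same power of $t$, up to such factors. Hence $w_{j+3}$ represents the new contents and is zero on all ratios. The assertions of the lemma have been checked along the way.
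\end{proof}

For $F\in\mc R[1/M_jN_j]$ with homogeneous components $F_e$ in the $j$-th grading, put
$$
E_j^+(F)=\min_e\,(\ord_{M_j}F_e+e),\qquad E_j^-(F)=\min_e\,(\ord_{N_j}F_e-e).
$$
Write $\mc R=\mc R_0[u^{\pm1}]$, where $\mc R_0$ is the part of weight zero and $u$ is a ratio of weight one. Then $E_j^\pm$ is the Gauss extension, with $E_j^\pm(u)=\pm1$, of a divisorial valuation of $\mc R_0$. So it is a divisorial valuation.

\begin{lemma}\label{lem:inertia}
If $l\not\equiv j\pmod p$ and $v=E_l^\pm$, then $v(M_j)=v(N_j)=-k$ and $v\circ\phi_j=v$.
\end{lemma}

\begin{proof}
In the $l$-th grading, $Q_j$ has lowest weight $-k$ and highest weight $k$. Its homogeneous components do not involve $x_0$, so they are prime to $M_lN_l$. Thus $v(Q_j)=-k$. The other terms of $M_j$ and $N_j$ are polynomials of degree at most $d$ in the $x_i$ over $\C[t^{\pm1}]$, and $v(x_i)\geq-1$. It follows that $v(M_j)=v(N_j)=-k$ and
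$$
v(N_j/M_j-1)\geq k-d=3 .
$$

Write $\mc R=\mc R_0[u^{\pm1}]$ for the $l$-th grading. The ring $\mc R_0$ is generated by $t^{\pm1}$, the ratios of weight zero, the $x_i$ of weight zero, and possibly one element $(x_i-c)/u$. For every ratio $u'$, we have $v(\phi_j(u')/u'-1)\geq3$. For every $i$, the difference $\phi_j(x_i)-x_i$ is zero or of the form $(N_j/M_j-1)(x_i-c')$ with $c'\in\{0,1\}$. Hence each generator $G$ of $\mc R_0$ satisfies $v(G)\geq0$ and $v(\phi_j(G)-G)\geq2$. The same then holds for every $G\in\mc R_0$.

The prime that defines $v$ has value one, and the elements of $\mc R_0$ prime to it have value zero. Every nonzero homogeneous $F\in\mc R$ is a product of such elements and a power of $u$, so $v(\phi_j(F)-F)>v(F)$. Since $v$ is the minimum over the homogeneous components, this inequality holds for all nonzero $F\in\mc R$. Hence $v\circ\phi_j=v$.
\end{proof}

\subsection{Linear series}
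Let $\deg$ be the degree on $\mc R$ for which $x_0$ has degree $d$, the variables $x_1,\dots,x_r$ have degree one, and the other coordinates have degree zero. Let $\deg_t$ be the highest exponent of $t$. Then $M_j$ and $N_j$ have $\deg=d$ and $\deg_t=0$. In each of our gradings, either degree of an element is the maximum of that degree over its homogeneous components.

For $\beta=(\beta_j,\dots,\beta_{j+p-1})\in\R^p$ and $s\in\R$, let $H_j(\beta,s)$ be the space of all $F\in\mc R$ such that
\begin{equation}\label{eq:H}
\begin{gathered}
E_l^\pm(F)\geq\beta_l-k\sum_{l'\neq l}\beta_{l'}\quad(j\leq l<j+p),\\
\deg F\leq d\sum_l\beta_l,\qquad\deg_tF\leq0,\qquad w_j(F)\geq-s .
\end{gathered}
\end{equation}
Put
$$
v_j(\beta,s)=\limsup_{m\to\infty}\frac{\dim H_j(m\beta,ms)}{m^n/n!}.
$$

\begin{lemma}\label{lem:bounds}
Let $\beta$ range over a bounded set. There is a constant $c_0$, independent of $j$, $s$ and $m\geq1$, such that every monomial of every $F\in H_j(m\beta,ms)$ has its $z$-exponents in $[-c_0m,c_0m]$ and its $t$-exponent in $[-m(s+c_0(j+1)),0]$. In particular, uniformly in $j$,
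$$
v_j(\beta,s)\lesssim\max\{s+c_0(j+1),0\}.
$$
\end{lemma}

\begin{proof}
All implied constants are independent of $j$, $s$ and $m$. We have $\deg F=O(m)$. This bounds the exponents of the $x_i$, as well as the orders of the homogeneous components of $F$ along $M_l$ and $N_l$. The conditions on $E_l^\pm$ then show that all weights of $F$, in every grading, are $O(m)$. This bounds the remaining $z$-exponents.

Let $\partial_1,\dots,\partial_{n-1}$ be the partial derivatives with respect to $z$. We claim that
\begin{equation}\label{eq:derivative}
w_j(\partial_iG)\geq w_j(G)-O(j+1)
\end{equation}
for every rational function $G$. For $j=0$, this is clear from the definition of $w_0$. The derivation $\phi_j\partial_i\phi_j^{-1}$ is a linear combination of the $\partial_{i'}$ with coefficients in $\mc R[1/M_jN_j]$. These coefficients depend only on $j$ modulo $2p$, so Lemma \ref{lem:simulate} bounds their $w_j$-values from below, uniformly in $j$. The claim follows by induction.

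After multiplying $F$ by a product of $O(m)$ ratios, which changes $w_j(F)$ by $O(m)$, we may assume that $F=\sum_I f_I(t)z^I$ is a polynomial of degree $O(m)$ in $z$. Taylor's formula gives
$$
f_I(t)=\sum_J\frac{(-z)^J}{I!\,J!}\,\partial^{I+J}F .
$$
By \eqref{eq:derivative} and Lemma \ref{lem:simulate}, we obtain $\ord_tf_I=w_j(f_I)\geq-ms-O(m(j+1))$.
\end{proof}

The spaces $H_j$ are complete linear series. Indeed, \eqref{eq:H} gives lower bounds for the distinct divisorial valuations $E_l^\pm$, $-\deg$, $-\deg_t$ and $w_j$, none of which has a center on $U$. Choose a smooth projective compactification $Z_j$ of $U$ whose boundary is a divisor containing all of them as components. Let $D_j(\beta,s)$ be the boundary divisor whose coefficients along these components are the negatives of the lower bounds, and whose other coefficients equal a large integer. By Lemma \ref{lem:bounds}, for $(\beta,s)$ in any given bounded set, this integer can be chosen so that the other components impose no further condition. Then
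\begin{equation}\label{eq:complete}
H_j(m\beta,ms)=H^0(Z_j,\lfloor mD_j(\beta,s)\rfloor),\qquad v_j(\beta,s)=\vol(D_j(\beta,s)).
\end{equation}
In particular, $v_j$ is continuous and homogeneous of degree $n$.

\begin{lemma}\label{lem:mutation}
Suppose that
\begin{equation}\label{eq:recurrence}
\beta_j+\beta_{j+p}=2k(\beta_{j+1}+\dots+\beta_{j+p-1}).
\end{equation}
Then, with $s'=s-(\beta_j-\beta_{j+p})\gamma_j$, we have
$$
v_j\big((\beta_j,\dots,\beta_{j+p-1}),s\big)=v_{j+1}\big((\beta_{j+1},\dots,\beta_{j+p}),s'\big).
$$
\end{lemma}

\begin{proof}
By continuity and homogeneity, we may assume that the $\beta_l$ are integers. Write $M=M_j$ and $N=N_j$, and let
$$
b=\frac{\beta_j-\beta_{j+p}}2=\beta_j-k(\beta_{j+1}+\dots+\beta_{j+p-1}).
$$
Consider the linear automorphism of $\mc R[1/MN]$ given by
$$
F\longmapsto F'=(MN)^{-b}\phi_j^{-1}(F)=\sum_eF_e\,M^{e-b}N^{-e-b}.
$$
We check that it identifies the two spaces defined by \eqref{eq:H}.

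The conditions $E_j^\pm(F)\geq b$ say exactly that $F'\in\mc R$. Since $M_{j+p}=N$ and $N_{j+p}=M$, the conditions $E_{j+p}^\pm(F')\geq-b$ say exactly that $F\in\mc R$. Here $b$ and $-b$ are the bounds prescribed by \eqref{eq:H}.

For $j<l<j+p$, Lemma \ref{lem:inertia} gives $E_l^\pm(F')=E_l^\pm(F)+2kb$. The prescribed bound also increases by $k(\beta_j-\beta_{j+p})=2kb$. Similarly, $\deg F'=\deg F-2db$ and $\deg_tF'=\deg_tF$, which matches the change in the bounds for the degrees. Finally, Lemma \ref{lem:simulate} gives
$$
w_{j+1}(F')=w_j\big((MN)^{-b}F\big)=w_j(F)+2b\gamma_j ,
$$
which matches the change from $-s$ to $-s'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:machine2}]
$(1)$ The characteristic polynomial of \eqref{eq:recurrence} is
$$
\psi(y)=y^p+1-2k(y+\dots+y^{p-1}).
$$
Since $\psi(1)<0$, it has a real root $\lambda>1$, which is an algebraic unit. With $h=2k+1$, we have $(y-1)\psi(y)=y^p(y-h)+(hy-1)$ and
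$$
|hy-1|^2-|y-h|^2=(h^2-1)(|y|^2-1).
$$
As $p(h-1)^2>h^2-1$, it follows that $|y^p(y-h)|>|hy-1|$ on circles about the origin of radius slightly larger than one. By Rouch\'e's theorem, $\lambda$ is the only root of $\psi$ outside the closed unit disc. The polynomial $\psi$ is reciprocal, so $\lambda^{-1}$ is its only root in the open unit disc. Since $\lambda$ has norm $\pm1$, this root is a conjugate of $\lambda$. Note that $p$, $n$ and $\lambda$ depend only on the machine.

\medskip

\noindent$(2)$ Define $\theta,\beta^*\in\R^p$ by
$$
\theta_l=\lambda^{-l},\qquad\beta^*_l=\lambda^{-l}+\lambda^{l+1-p}\qquad(0\leq l<p).
$$
The largest entry of $\beta^*$ occurs twice, so $\beta^*_l-k\sum_{l'\neq l}\beta^*_{l'}<0$ for all $l$. The valuations in \eqref{eq:H} are bounded below on $t^{-1}$ and on the coordinates $z$, uniformly in $j$. Hence, for some $c>0$ independent of $j$, the space $H_j(m\beta^*,m/2)$ contains all polynomials of degree at most $cm$ in $t^{-1}$ and $z$. Thus, uniformly in $j$,
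\begin{equation}\label{eq:lower}
v_j(\beta^*,s)\gtrsim1\qquad\text{for }s\geq\tfrac12 .
\end{equation}

Put
$$
s_*=(1-\lambda^{-p})\sum_{l\geq0}\gamma_l\lambda^{-l}.
$$
Fix $j$, and let $\eps_j=\lambda^{-2j}$. The sequence $\beta_l=\lambda^{-l}+\eps_j\lambda^{l+1-p}$ satisfies \eqref{eq:recurrence}. Its first $p$ terms form the vector $(1-\eps_j)\theta+\eps_j\beta^*$, and $(\beta_j,\dots,\beta_{j+p-1})=\lambda^{-j}\beta^*$. Moreover,
$$
\sum_{l<j}(\beta_l-\beta_{l+p})\gamma_l=s_*-\lambda^{-j}u_j,
$$
where
$$
u_j=(1-\lambda^{-p})\Big(\sum_{l\geq j}\gamma_l\lambda^{j-l}+\sum_{l<j}\gamma_l\lambda^{l+1-j}\Big).
$$
The numbers $u_j$ are bounded and at least one. Applying Lemma \ref{lem:mutation} $j$ times, we find
\begin{equation}\label{eq:scaling}
v_0\big((1-\eps_j)\theta+\eps_j\beta^*,s\big)=\lambda^{-jn}\,v_j\big(\beta^*,\lambda^j(s-s_*)+u_j\big).
\end{equation}

On $Z_0$, let $B(s)=D_0(\theta,s)$ and $A=D_0(\beta^*,1)$. The divisor $A$ is big by \eqref{eq:lower}, and
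$$
(1-\eps_j)B(s)+\eps_jA=D_0\big((1-\eps_j)\theta+\eps_j\beta^*,\ s+\eps_j(1-s)\big).
$$
We estimate its volume using \eqref{eq:complete} and \eqref{eq:scaling}, from above by Lemma \ref{lem:bounds} and from below by \eqref{eq:lower}. Since $\vol(B(s)+\eps A)$ is monotone in $\eps$, the estimates extend from the geometric sequence $\eps_j$ to all small $\eps$. We obtain constants $c_1,c_2>0$ such that, for $|s-s_*|\leq1$,
\begin{equation}\label{eq:twosided}
\begin{aligned}
\vol(B(s)+\eps A)&\lesssim\eps^{(n-1)/2}\max\{s-s_*+c_1\eps^{1/2}|\log\eps|,\,0\},\\
\vol(B(s)+\eps A)&\gtrsim\eps^{n/2}\qquad\text{if }s\geq s_*-c_2\eps^{1/2}.
\end{aligned}
\end{equation}

By \eqref{eq:cost}, we have $s_*=a+\eta bS$, where
$$
a=\frac{(K-1)(1-\lambda^{-p})}{1-\lambda^{-1}},\qquad b=(1-\lambda^{-p})(\lambda^{6-p}+\lambda^{5-p}+\lambda^{4-p})>0
$$
lie in $\Q(\lambda)$. Now carry out the construction for both signs $\eta$, and mark the results by superscripts $\pm$. On the rational variety $Z=Z_0^+\times Z_0^-$, write
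$$
\frac1b\big(B^+(a+bx)\boxplus B^-(a-bx)\big)=B+xC .
$$
Then $B$ is a $\Q(\lambda)$-divisor, and $C$ is a difference of two prime divisors. Consider the volume of $B+xC+\eps(A^+\boxplus A^-)$ for $x$ near $S$. By \eqref{eq:twosided}, it vanishes unless $|x-S|\lesssim\eps^{1/2}|\log\eps|$, and it is $\lesssim\eps^n|\log\eps|^2$. It is also $\gtrsim\eps^n$ on an interval of length $\asymp\eps^{1/2}$. Hence its integral is $\eps^{n+1/2+o(1)}$, as required.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Line bundles with prescribed numerical Iitaka dimension}\label{sec:values}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We first realize all admissible numbers in one interval, and then move that interval around.

Apply Theorem \ref{thm:machine2} to the machine of Lemma \ref{lem:timer}, and put
$$
F=\Q(\lambda),\qquad g=[F:\Q],\qquad\Lambda=\lambda^{2p},\qquad r_0=2g^2+2 .
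$$
These data are now fixed. Let $(q_i)$ be a computable sequence of rationals in $[r_0,r_0+1]$, with lower limit $\underline q$ and upper limit $\overline q$. Let $(m_j)$ be the sequence given by Lemma \ref{lem:timer}. For $i=0,1$, put
$$
S_i=\sum_{j\equiv i\bmod2}\Lambda^{-m_j},\qquad\xi_i=(1,\lambda,\dots,\lambda^{g-1},S_i)\in\R^{g+1}.
$$

Consider the function
$$
\varphi(u)=\min_j\max\{m_j,\,u-m_{j+2}\}.
$$
It equals $m_j$ on $[m_j+m_{j+1},m_j+m_{j+2}]$, and it equals $u-m_{j+2}$ on $[m_j+m_{j+2},m_{j+1}+m_{j+2}]$. Therefore,
\begin{equation}\label{eq:phi}
\limsup_{u\to\infty}\frac{\varphi(u)}u=\frac1{1+\underline q},\qquad\liminf_{u\to\infty}\frac{\varphi(u)}u=\frac1{1+\overline q^{\,2}}.
\end{equation}

\begin{lemma}\label{lem:diophantine}
For large $u$, we have
$$
\min_{i=0,1}\ \min_{v\in\Z^{g+1}\setminus\{0\}}\big(|v|+\Lambda^u|v\cdot\xi_i|\big)\asymp\Lambda^{\varphi(u)}.
$$
\end{lemma}

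\begin{proof}
Let $j\equiv i\bmod2$. The partial sum of $S_i$ ending with $\Lambda^{-m_j}$ lies in $\Z[\lambda]$. By Theorem \ref{thm:machine2} $(1)$, its largest conjugate is $\asymp\Lambda^{m_j}$. Subtracting it from $S_i$, we get a vector $v_j\in\Z^{g+1}$ with last coordinate one such that
$$
|v_j|\asymp\Lambda^{m_j},\qquad v_j\cdot\xi_i\asymp\Lambda^{-m_{j+2}}.
$$
These vectors give the upper bound. They also give the lower bound for all nonzero multiples of the $v_j$.

Let $v$ be any other integer vector with $|v|$ large, and let $q$ be its last coordinate. Choose $j\equiv i\bmod 2$ with $\Lambda^{m_j}\leq|v|^{2g}<\Lambda^{m_{j+2}}$. Then $(v-qv_j)\cdot\xi_i$ is a nonzero element of $\Z[\lambda]$ whose conjugates are $\lesssim|v|\Lambda^{m_j}$. Its norm is a nonzero integer, so
$$
|(v-qv_j)\cdot\xi_i|\gtrsim(|v|\Lambda^{m_j})^{1-g}\geq|v|^{-2g^2}.
$$
The term $|qv_j\cdot\xi_i|\lesssim|v|\Lambda^{-m_{j+2}}$ is negligible compared with $(|v|\Lambda^{m_j})^{1-g}$, because
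$$
|v|^g\Lambda^{(g-1)m_j-m_{j+2}}\leq\Lambda^{(g-1)m_j-m_{j+2}/2}\longrightarrow0 .
$$
Thus $|v\cdot\xi_i|\gtrsim|v|^{-2g^2}$. Together with \eqref{eq:phi}, this gives
$$
|v|+\Lambda^u|v\cdot\xi_i|\gtrsim\Lambda^{u/(2g^2+1)}\geq\Lambda^{\varphi(u)}.
$$
Finitely many nonzero vectors $v$ remain. Applying the above to their large multiples shows that $v\cdot\xi_i\neq0$, so the expression is $\gtrsim\Lambda^u$ for them.
\end{proof}

\begin{proposition}\label{prop:interval}
There are rational numbers $c_1>0$ and $c_2$, independent of $(q_i)$, such that for every sequence $(q_i)$ as above, some pseudoeffective Cartier divisor $L$ on a smooth projective variety satisfies
$$
\kappa_{\inf}(L)=c_2-\frac{c_1}{1+\underline q},\qquad\kappa_{\sup}(L)=c_2-\frac{c_1}{1+\overline q^{\,2}}.
$$
\end{proposition}

\begin{proof}
The matrix $\Theta_i=|\xi_i|^2I-\xi_i\xi_i^T$ is positive semidefinite with kernel $\R\xi_i$, and
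$$
v^T(\Theta_i+\eps I)^{-1}v\asymp|v|^2+\eps^{-1}(v\cdot\xi_i)^2 .
$$
Let $\Theta=\Theta_0\boxplus\Theta_1$, a class on $E^{2g+2}$, and write $\eps=\Lambda^{-2u}$. Then $\vol(\Theta+\eps I)\asymp\eps^2$, and Lemma \ref{lem:diophantine} gives $\tau(\Theta+\eps I)\asymp\eps^{\varphi(u)/u}$.

Apply Lemma \ref{lem:bundle} to the classes $\pi^*\Theta-\delta G$ on $Y_{2g+2}$ with $0\leq\delta\leq1$, and to the big class $\pi^*I$. By Lemma \ref{lem:blowup}, we obtain a pseudoeffective $\R$-divisor $D$ on a variety of dimension $2g+3$ with $V_D(\eps)\asymp\eps^{2+\varphi(u)/u}$. By \eqref{eq:phi},
$$
\kappa_{\inf}(D)=2g+1-\frac1{1+\underline q},\qquad\kappa_{\sup}(D)=2g+1-\frac1{1+\overline q^{\,2}}.
$$

The coefficients of $D$ can be taken in
$$
F+FS_0+FS_1+\Q S_0^2+\Q S_1^2 .
$$
By Theorem \ref{thm:machine2}, each $S_i$ is isolated over $F$. By the remark after Definition \ref{def:isolated}, $S_i^2$ is isolated over $\Q+FS_i$, and $\lambda^lS_i$ is isolated over $F$. So we can apply Proposition \ref{prop:eliminate} to remove first $S_0^2$ and $S_1^2$, and then the numbers $\lambda^lS_i$ with $0\leq l<g$, one at a time. This leaves an $F$-divisor. One more application, using Lemma \ref{lem:algebraic}, gives a $\Q$-divisor, and we let $L$ be an integral multiple of it. None of the types involved depends on $(q_i)$, so the assertion follows.
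\end{proof}

The next construction lets us reach values arbitrarily close to one.

\begin{proposition}\label{prop:shrink}
Let $L_0$ be a pseudoeffective Cartier divisor on a smooth projective variety $X_0$ that is not numerically trivial, and let $r\geq3$ be an odd integer. Then there is a pseudoeffective Cartier divisor $L$ on a smooth projective variety such that
$$
\kappa_\diamond(L)=1+\frac{1+\kappa_\diamond(L_0)}r\qquad(\diamond=\sup,\inf).
$$
\end{proposition}

\begin{proof}
Let $n_0=\dim X_0$, and let $A_0$ be ample on $X_0$. The field $F'=\Q(2^{1/r})$ has exactly one real place $\iota$. On $Y_r\times X_0$, consider the classes
$$
(\pi^*Q_x-\delta G)\boxplus\delta L_0\qquad(x\in F'\otimes\R,\ \Tr x=1,\ \delta\in\R),
$$
and the big class $\pi^*H_{F'}\boxplus A_0$. Apply Lemma \ref{lem:bundle} to an $r$-dimensional rational simplex containing $(\mathbf e,0)$ in its interior, and clear denominators. We get a Cartier divisor $L$ on a variety of dimension $2r+n_0$.

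By \eqref{eq:trace}, the integrand vanishes unless $|x_\sigma|<\eps$ for all $\sigma\neq\iota$. The set of these $x$ has measure $\asymp\eps^{r-1}$. On this set, $Q_x+\eps H_{F'}$ is at most a constant multiple of the form
$$
Q^\eps(y)=y_\iota^2+\eps\sum_{\sigma\neq\iota}|y_\sigma|^2,
$$
and the two forms are comparable when $|x_\sigma|<\eps/2$ for all $\sigma\neq\iota$.

We have $\vol(Q^\eps)\asymp\eps^{r-1}$. The trace pairing identifies the lattice in the definition of $\tau$ with the inverse different of $F'$, and it identifies the inverse of $Q^\eps$ with the form
$$
v_\iota^2+\eps^{-1}\sum_{\sigma\neq\iota}|v_\sigma|^2\ \geq\ r\,\eps^{-(r-1)/r}\,|N_{F'/\Q}(v)|^{2/r}.
$$
The norms of nonzero elements of a fractional ideal are bounded away from zero. Together with Minkowski's theorem, this gives $\tau(Q^\eps)\asymp\tau_\eps:=\eps^{1-1/r}$.

By Lemma \ref{lem:blowup}, and since $-L_0$ is not pseudoeffective, the integrand vanishes unless $|\delta|\lesssim\tau_\eps$. The factor $\vol(\delta L_0+\eps A_0)$ is nondecreasing in $\delta$, and it is $\asymp\tau_\eps^{n_0}V_{L_0}(\eps^{1/r})$ when $\delta\asymp\tau_\eps$. Using Lemma \ref{lem:blowup} again, we conclude that
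$$
V_L(\eps)\asymp\eps^{2(r-1)}\,\tau_\eps^{\,n_0+1}\,V_{L_0}(\eps^{1/r}).
$$
Therefore,
$$
\kappa_\diamond(L)=n_0+2-\Big(1-\frac1r\Big)(n_0+1)-\frac{n_0-\kappa_\diamond(L_0)}r=1+\frac{1+\kappa_\diamond(L_0)}r .
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, $(2)\Rightarrow(1)$]
By Lemma \ref{lem:compare}, it is enough to realize $\alpha$ as $\kappa_\diamond(L)$. The values $0$ and $1$ are taken by $\mc O$ and $\mc O(1)$ on $\PP^1$, so assume that $\alpha>1$.

The formula for $\kappa_\diamond$ in Proposition \ref{prop:interval} defines an increasing homeomorphism $f$ from $[r_0,r_0+1]$ onto an interval $J$ with rational endpoints, and $f^{-1}$ is computable. If $\alpha'\in J\cap\mc E_\diamond$, then $f^{-1}(\alpha')\in\mc E_\diamond$. After truncation, the sequence defining $f^{-1}(\alpha')$ lies in $[r_0,r_0+1]$. Hence every element of $J\cap\mc E_\diamond$ is realized. In particular, $J\subseteq[1,\infty)$.

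The intervals $lJ$ for $l=1,2,\dots$ cover a half-line $[c,\infty)$ with $c\geq1$. By \eqref{eq:power}, every element of $\mc E_\diamond\cap[c,\infty)$ is realized. Choose an odd integer $r\geq3$ with $r(\alpha-1)-1\geq c$. This number lies in $\mc E_\diamond$, so it equals $\kappa_\diamond(L_0)$ for some Cartier divisor $L_0$. Proposition \ref{prop:shrink} now gives a Cartier divisor $L$ with $\kappa_\diamond(L)=\alpha$.

All the polynomials, valuations, blow-ups and projective bundles used above can be chosen over $\Q$. Hence so can $X$ and $L$.
\end{proof}

Our construction controls one of the two exponents at a time, and the varieties have very large dimension. We do not know the answer to the following.

\begin{question}
Which pairs $(\kappa^{\R}_{\sigma,\inf}(L),\kappa^{\R}_{\sigma,\sup}(L))$ occur for Cartier divisors $L$? Can the two numbers be equal and noncomputable? What is the smallest dimension in which a noncomputable value occurs?
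\end{question}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Abundant divisors}\label{sec:abundant}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{proof}[Proof of Theorem \ref{thm:abundant}]
By Theorem \ref{thm:main}, there is a pseudoeffective Cartier divisor $L_0$ on a smooth projective variety $X_0$ with $\kappa_\diamond(L_0)=2\alpha-3$. Put $n_0=\dim X_0$. On $Y=E^2\times X_0$, let $\Phi$ be a fiber of the projection to the first copy of $E$, and let $C$ be a Cartier divisor of class $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)\boxplus L_0$. Let
$$
\pi\colon X=\PP(\mc O_Y\oplus\mc O_Y(C))\to Y,
$$
and let $\Gamma$ be the tautological divisor cut out by the summand $\mc O_Y$. We take
$$
L=\Gamma+2\pi^*\Phi .
$$

In the decomposition $\pi_*\mc O_X(m\Gamma)=\bigoplus_{j=0}^m\mc O_Y(jC)$, the nonzero sections of the $j$-th summand vanish along $\Gamma$ to order $m-j$. Choose a $\Z$-divisor $A_0$ on $X_0$ such that $A_0$ and $A_0+L_0$ are ample. Then $A=\Gamma+\pi^*(2I\boxplus A_0)$ is ample. The summands for $tL+A$ correspond to the classes
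$$
\begin{pmatrix}2t+2&x\\x&2\end{pmatrix}\boxplus(xL_0+A_0),\qquad0\leq x\leq t+1 .
$$
Such a class is big if $x<2\sqrt{t+1}$, and it is not pseudoeffective if $x>2\sqrt{t+1}$. Hence
\begin{equation}\label{eq:ord}
\ord_\Gamma(\|tL+A\|)=t+1-2\sqrt{t+1}\qquad\text{for }t\geq3 .
\end{equation}
Dividing by $t$ and letting $t\to\infty$, we get $\ord_\Gamma(\|L\|)=1$. Since $2\pi^*\Phi$ is base point free, it follows that $P_\sigma(L)=2\pi^*\Phi$. Both $\kappa$ and $\nu_{\BDPP}$ are computed by the positive part, so $\kappa(L)=\nu_{\BDPP}(L)=1$.

On the other hand, $L$ is the divisor constructed in Lemma \ref{lem:bundle} from the classes $2\Phi+xC$ with $0\leq x\leq1$. Thus
\begin{equation}\label{eq:abundantvol}
\begin{aligned}
V_L(\eps)&\asymp\int_0^1\max\{\eps(2+\eps)-x^2,0\}\,\vol(xL_0+\eps A_0)\,dx\\
&\asymp\eps^{(n_0+3)/2}\,V_{L_0}(\eps^{1/2}).
\end{aligned}
\end{equation}
As $\dim X=n_0+3$, we obtain $\kappa_\diamond(L)=(3+\kappa_\diamond(L_0))/2=\alpha$. Lemma \ref{lem:compare} finishes the proof.
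\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:nakayama}]
In the construction above, take $X_0=\PP^1$ and let $L_0$ be a point. Then $X$ is a fourfold, and $V_L(\eps)\asymp\eps^2$ by \eqref{eq:abundantvol}. By Lemma \ref{lem:compare}, all the integer-valued and real-valued versions of $\kappa_\sigma(L)$ and $\kappa_{\vol}(L)$ in \cite[Question 3.8]{CP} equal two. By \cite[Proposition 3.1]{CP}, we have $\kappa_\nu(L)\geq2$.

However, $\kappa(L)=\nu_{\BDPP}(L)=1$, and all numerical Iitaka dimensions of the nef divisor $P_\sigma(L)$ equal one. This answers the first two questions. Finally, \eqref{eq:ord} shows that
$$
t\ord_\Gamma(\|L\|)-\ord_\Gamma(\|tL+A\|)=2\sqrt{t+1}-1\qquad\text{for }t\geq3,
$$
which is unbounded.
\end{proof}

\begin{thebibliography}{BDPP}

\bibitem[BBS]{BBS} V. Becher, Y. Bugeaud, and T. Slaman, \textit{The irrationality exponents of computable numbers}, Proc. Amer. Math. Soc. \textbf{144} (2016), 1509--1521.

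\bibitem[Bl]{Bl} J. Blanc, \textit{Dynamical degrees of (pseudo)-automorphisms fixing cubic hypersurfaces}, Indiana Univ. Math. J. \textbf{62} (2013), 1143--1164.

\bibitem[BDPP]{BDPP} S. Boucksom, J.-P. Demailly, M. P\u{a}un, and Th. Peternell, \textit{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. \textbf{22} (2013), 201--248.

\bibitem[CS]{CS} G. Call and J. Silverman, \textit{Canonical heights on varieties with morphisms}, Compositio Math. \textbf{89} (1993), 163--205.

\bibitem[CP]{CP} S. Choi and J. Park, \textit{Comparing numerical Iitaka dimensions again}, arXiv:2111.00934.

\bibitem[C]{C} S. D. Cutkosky, \textit{Zariski decomposition of divisors on algebraic varieties}, Duke Math. J. \textbf{53} (1986), 149--156.

\bibitem[FLT]{FLT} S. Filip, J. Lesieutre, and V. Tosatti, \textit{The volume of a divisor and cusp excursions of geodesics in hyperbolic manifolds}, arXiv:2312.01012.

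\bibitem[GHK]{GHK} M. Gross, P. Hacking, and S. Keel, \textit{Birational geometry of cluster algebras}, Algebr. Geom. \textbf{2} (2015), 137--175.

\bibitem[KLM]{KLM} A. K\"uronya, V. Lozovanu, and C. Maclean, \textit{Volume functions of linear series}, Math. Ann. \textbf{356} (2013), 635--652.

\bibitem[Laz]{Laz} R. Lazarsfeld, \textit{Positivity in algebraic geometry II}, Ergeb. Math. Grenzgeb. (3) \textbf{49}, Springer, Berlin, 2004.

\bibitem[Leh]{Leh} B. Lehmann, \textit{Comparing numerical dimensions}, Algebra Number Theory \textbf{7} (2013), 1065--1100.

\bibitem[Les]{Les} J. Lesieutre, \textit{Notions of numerical Iitaka dimension do not coincide}, J. Algebraic Geom. \textbf{31} (2022), 113--126.

\bibitem[Me]{Me} T. Meyerovitch, \textit{Growth-type invariants for $\Z^d$ subshifts of finite type and arithmetical classes of real numbers}, Invent. Math. \textbf{184} (2011), 567--589.

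\bibitem[Mi]{Mi} M. Minsky, \textit{Computation: finite and infinite machines}, Prentice-Hall, Englewood Cliffs, 1967.

\bibitem[N]{N} N. Nakayama, \textit{Zariski-decomposition and abundance}, MSJ Memoirs \textbf{14}, Mathematical Society of Japan, Tokyo, 2004.

\bibitem[TT]{TT} T. Tsuda and T. Takenawa, \textit{Tropical representation of Weyl groups associated with certain rational varieties}, Adv. Math. \textbf{221} (2009), 936--954.

\bibitem[ZW]{ZW} X. Zheng and K. Weihrauch, \textit{The arithmetical hierarchy of real numbers}, Math. Log. Q. \textbf{47} (2001), 51--65.

\end{thebibliography}
\end{document}
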